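\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.05in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fk}{\mathfrak k}
\newcommand{\bo}{{\boldsymbol\omega}}
\newcommand{\bq}{\mathbf q}
\newcommand{\Poly}{\operatorname{Poly}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Measure complexity, local uniformity and M\"obius disjointness}
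\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Sarnak's M\"obius disjointness conjecture for every topological dynamical system whose invariant measures have measure complexity weaker than $\exp(n^\tau)$ for some $\tau<1/2$. Earlier criteria of this kind required sub-polynomial or sub-linear complexity.

The main input, also proved here, is the local uniformity conjecture: the M\"obius and Liouville functions do not correlate with nilsequences on almost all intervals of length $H$, however slowly $H$ tends to infinity. By a theorem of Tao, this gives the logarithmically averaged Sarnak conjecture for all systems of zero entropy, and the logarithmically averaged Chowla conjecture of all orders.
\end{abstract}

\maketitle

\section{Introduction}

Let $\lambda$ be the Liouville function, so that $\lambda(n)=(-1)^k$ when $n$ has $k$ prime factors counted with multiplicity. The M\"obius function $\mu$ agrees with $\lambda$ on the squarefree integers and vanishes elsewhere. A topological dynamical system (t.d.s.) is a homeomorphism $T$ of a compact metric space $(X,d)$. Sarnak \cite{Sar} proposed the following.

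\medskip
\noindent{\bf M\"obius Disjointness Conjecture.} {\em If $(X,T)$ has zero topological entropy, then
\begin{equation}\label{sarnak}
\lim_{N\to\infty}\frac1N\sum_{n\le N}\mu(n)f(T^nx)=0\qquad\text{for all }f\in C(X),\ x\in X.
\end{equation}}

Huang, Wang and Ye \cite{HWY} approached it through measure complexity. Put $\overline d_n(x,y)=\frac1n\sum_{i<n}d(T^ix,T^iy)$. For an invariant Borel probability measure $\rho$, let $S_n(d,\rho,\epsilon)$ be the least number of open $\overline d_n$-balls of radius $\epsilon$ whose union has measure greater than $1-\epsilon$. The measure complexity of $\rho$ is {\em weaker than} $U(n)$ if
$$\liminf_{n\to\infty}S_n(d,\rho,\epsilon)/U(n)=0\qquad\text{for every }\epsilon>0.$$
They proved \eqref{sarnak} when every $\rho$ has complexity weaker than $n^\tau$ for all $\tau>0$. They also observed that the two-point Chowla conjecture would allow $U(n)=n$. A recent preprint of OpenAI \cite{OAI} proves that conjecture, and so $U(n)=n$ is the best previous criterion that we know of. With logarithmic averages, $U(n)=n$ had been reached by Huang, Xu and Ye \cite{HXY}. In that setting Frantzikinakis and Host \cite{FH} treated zero entropy systems with countably many ergodic measures, and McNamara \cite{Mc} treated sub-quadratic word growth.

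Our main result allows stretched exponential growth, with ordinary averages.

\begin{thm}\label{main}
Let $(X,T)$ be a t.d.s. Suppose that each invariant measure has measure complexity weaker than $\exp(n^\tau)$ for some $\tau<1/2$, which may depend on the measure. Then \eqref{sarnak} holds.
\end{thm}

As in \cite{HWY}, it is deduced from a statement about one orbit.

\medskip
\noindent{\bf Theorem 1.1$'$.} {\em Suppose that $\frac1{N_i}\sum_{n\le N_i}\delta_{T^nx}$ converges weakly$^*$ to $\rho$, and that $\rho$ has measure complexity weaker than $\exp(n^\tau)$ with $\tau<1/2$. Then $\frac1{N_i}\sum_{n\le N_i}\mu(n)f(T^nx)\to0$ for every $f\in C(X)$.}
\medskip

We now describe its arithmetic input and some consequences.

\subsection{Local uniformity}
Let $G$ be a connected, simply connected nilpotent Lie group with a lattice $\Gamma$. Let $\fg=\fg_0=\fg_1\supseteq\dots\supseteq\fg_{s+1}=0$ be a filtration of its Lie algebra by rational subspaces, with $[\fg_i,\fg_j]\subseteq\fg_{i+j}$. The {\em polynomial sequences} $g(n)=\exp(\sum_{i=0}^sX_in^i)$, $X_i\in\fg_i$, form a group $\Poly(\fg)$. It is stable under real affine changes of the variable $n$.

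\begin{thm}\label{local}
Let $\vartheta$ be $\mu$ or $\lambda$, and let $F:G/\Gamma\to\mathbb C$ be Lipschitz. Then
$$\lim_{H\to\infty}\limsup_{X\to\infty}\frac1X\int_X^{2X}\sup_{g\in\Poly(\fg)}\Big|\frac1H\sum_{x<n\le x+H}\vartheta(n)\overline{F(g(n)\Gamma)}\Big|\,dx=0.$$
\end{thm}

On subdividing intervals, one sees that the average is $o(1)$ for every choice of $H=H(X)\le X$ tending to infinity. The inverse theorem for the Gowers norms \cite{GTZ} then gives, for every $s$,
\begin{equation}\label{gowers}
\lim_{H\to\infty}\limsup_{X\to\infty}\frac1X\sum_{x\le X}\|\vartheta(x+\cdot)\|_{U^s[H]}=0.
\end{equation}

For constant $F$ this is the theorem of Matom\"aki and Radziwi\l\l\ \cite{MR}. Linear phases were handled for $H\ge X^\theta$ by Matom\"aki, Radziwi\l\l\ and Tao \cite{MRT}. Walsh \cite{W1} lowered the range, and Pilatte \cite{Pi} reached $H\ge\exp((\log X)^{2/5+\epsilon})$. Under GRH, Walsh \cite{W2} reached $H\ge(\log X)^{\psi(X)}$ with $\psi\to\infty$. For general nilsequences the record is the following result, which we shall use.

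\medskip
\noindent{\bf Theorem A} (Matom\"aki, Radziwi\l\l, Tao, Ter\"av\"ainen and Ziegler \cite[Theorem 4.3]{MRTTZ}){\bf .} {\em Fix $0<\theta<1/2$. As $X\to\infty$, the average in Theorem \ref{local} tends to $0$ uniformly for $X^\theta\le H\le X^{1-\theta}$.}

\subsection{The logarithmic conjectures}
With logarithmic averages, the complexity hypothesis can be dropped.

\begin{cor}\label{log}
If $(X,T)$ has zero topological entropy, then
$$\sum_{n\le N}\frac{\mu(n)f(T^nx)}n=o(\log N)\qquad\text{for all }f\in C(X),\ x\in X.$$
Moreover, for any distinct integers $h_1,\dots,h_k\ge0$,
$$\sum_{n\le N}\frac{\lambda(n+h_1)\cdots\lambda(n+h_k)}n=o(\log N).$$
\end{cor}

The second assertion was known for $k=2$ and for odd $k$; see the account in \cite{Pi}.

\subsection{Subshifts and skew products}

\begin{cor}\label{apps}
Let $\tau<1/2$. Then \eqref{sarnak} holds in each of the following cases.
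\begin{enumerate}
\item $X$ is a subshift with at most $\exp(n^\tau)$ words of length $n$, for infinitely many $n$.
\item $T(x,y)=(x+\alpha,y+h(x))$ on $\mathbb T^2$, with $h$ H\"older continuous.
\item $T$ is a $C^1$ diffeomorphism of a compact manifold and $\|DT^n\|\ll\exp(n^\tau)$.
\end{enumerate}
\end{cor}

Case (2) was proved in \cite{HWY} for $h\in C^\infty$, and by de Faveri \cite{dF} for $h\in C^{1+\epsilon}$. We do not prove \eqref{sarnak}, with ordinary averages, for all systems of zero entropy; see Remark \ref{limit}.

\subsection{The method and its sources}
To prove Theorem \ref{local} we transport a correlation from intervals of length $H$ to intervals of length $H^K$, with a summable loss, until Theorem A applies. This requires comparing the dilates of a function $g$ by primes much larger than $H$. We first write $g$, approximately, as an average of dilates by $\ell$ small primes of nilsequences on far longer intervals. The comparison becomes an average over two $\ell$-tuples of primes. It can be evaluated when the tuples share at least $\ell/100$ entries, and we recover the case of independent tuples by polynomial extrapolation (Lemma \ref{extra}).

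Passing between scales with powers of a short prime sum goes back to \cite{MR}. The use of the Tur\'an--Kubilius inequality to relate different intervals comes from \cite{MRT}. Lifting frequencies to longer intervals is due to Walsh \cite{W1,W2} and was developed in \cite{Pi}; gluing statements for nilsequences appear in \cite{MRTTZ}. Section 2 rests on the theory of Green and Tao \cite{GTreg,GTnil}. Lemma \ref{sub} is a subsampling argument of the kind used in \cite{AVKK,AIM}, and Lemma \ref{vn} follows \cite{FHK,Tao}. We do not use \cite{OAI}.

\section{Some basic properties of polynomial sequences}

In Sections 2 and 3 we fix $G/\Gamma$, the filtration and $F$, with $|F|\le1$. All constants may depend on them, and all size parameters are assumed to be large. Let $\cN$ be the set of sequences $F(g(n)\Gamma)$, $g\in\Poly(\fg)$. Replacing $G$ by $G\times\R$ and $F$ by $F(x)e^{2\pi i\theta}$, we may assume that $\cN$ is closed under multiplication by $e^{2\pi i(\alpha n+\beta)}$.

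For a real interval $I$, let $\cK(I)$ be the convex hull of the restrictions of $\cN$ to $I\cap\Z$, and put
$$\ip f{f'}_{I,d}=\frac d{|I|}\sum_{n\in I,\ d\mid n}f(n)\overline{f'(n)}.$$
Each polynomial sequence is the product of one with bounded coefficients and one that is $\Gamma$-valued on $\Z$. Hence $\cK(I)$ is compact. For the same reason, the restrictions of $\cN$ to $\{1,\dots,Z\}$ have a $Z^{-1}$-net of size $Z^{O(1)}$ in the uniform norm.

\subsection{Factorization}
Identify $\fg$ with $\R^{\dim G}$ by a rational basis. Fix an integer $C_0$ that clears the denominators in the Baker--Campbell--Hausdorff formula and satisfies $\exp(C_0\Z^{\dim G})\subseteq\Gamma$. We work in a bounded power of $G$, and on an interval $I$ with midpoint $x$.

A sequence $\varepsilon$ is {\em $M$-smooth} if $\log\varepsilon$, as a polynomial in $(n-x)/|I|$, has coefficients of size at most $M$. A sequence $\gamma$ has {\em denominator} $b$ if $b\log\gamma$ has integer coefficients. In that case $\gamma(n)\Gamma$ has a period dividing $(C_0b)^{O(1)}$. Bounded products and inverses replace $M$ by $M^{O(1)}$, and replace $b$ by a divisor of $(C_0b)^{O(1)}$.

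A {\em subfiltration} $\fh$ is a filtration as above by rational subspaces $\fh_i$ of the ambient ones, with $\fh_0=\fh_1$. A {\em factorization of complexity $M$} is an identity $g=\varepsilon u\gamma$ in which $\varepsilon$ is $M$-smooth, $\gamma$ has denominator at most $M$, and $u\in\Poly(\fh)$, where each $\fh_i$ is spanned by integer vectors of size at most $M$.

For $i\ge1$, an {\em $i$-character of height $M$} is a nonzero linear form $\xi$ on $\fh_i$ that is given by integer coefficients of size at most $M$ and vanishes on $\fh_{i+1}$ and on $[\fh_j,\fh_{i-j}]$ for $0<j<i$. For $u=\exp(\sum X_jn^j)\in\Poly(\fh)$ put $\xi(u)=\xi(X_i)$. This is additive in $u$, and the substitution $n\mapsto r+dn$ multiplies it by $d^i$. We call $u$ {\em $(M,d)$-irrational} if
$$\|d^i\xi(u)\|_{\R/\Z}\ge M(d/|I|)^i$$
for every $i$ and every $i$-character $\xi$ of height $M$. This implies $(M,1)$-irrationality. Conversely, $(Md^s,1)$-irrationality implies $(M,d)$-irrationality.

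The basic operation is the following {\em reduction}. Suppose that $\xi(u)=\alpha+a$ with $a\in\Z$ and $|\alpha|\le M|I|^{-i}$. Let $Y\in\fh_i$ be rational with $\xi(Y)=1$, and write
\begin{equation}\label{red}
u(n)=\exp\big(\alpha(n-x)^iY\big)\,u'(n)\,\exp(an^iY).
\end{equation}
Then $\xi(u')=0$, so $u'\in\Poly(\fh')$, where $\fh'$ is obtained by replacing $\fh_i$ with $\ker\xi$. When $i=1$ we also remove the constant $\xi(\log u')$, by moving its fractional part into the left factor and its integer part into the right factor. If the data have height at most $M$, this is a factorization of complexity $M^{O(1)}$.

\begin{lem}\label{fact}
There is a constant $A_0$ for which the following statements hold.
\begin{enumerate}
\item Let $g\in\Poly(\fh)$, with $\fh$ of height at most $M_0$, and let $A\ge1$. For some $M_0\le M\le M_0^{O_A(1)}$ there is a factorization $g=\varepsilon u\gamma$ of complexity $M$, with all factors in $\Poly(\fh)$, such that $u$ is $(M^A,1)$-irrational in its own subfiltration.
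\item Let $g=\varepsilon u\gamma$ have complexity $M$ and denominator $b$. Suppose that $u$ is $(M^{A_0},d)$-irrational, $(d,C_0b)=1$ and $|I|\ge dM^{A_0}$. If $\Phi$ has bounded Lipschitz norm, then the means of $\Phi(g(n)\Gamma)$ over $I\cap\Z$ and over $I\cap d\Z$ differ by $O(1/M)$.
\item For every $A$ there is $A'$ with the following property. Let $u$ be $(M^{A'},1)$-irrational, $P\ge M^{A'}$ and $|I|\ge PM^{A'}$. Then $u$ is $(M^A,d)$-irrational for all but $PM^{-A}$ integers $d\in[P,2P]$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Repeat the reduction. Each use lowers $\sum_i\dim\fh_i$.

(2) Split $I$ into intervals of length $|I|/M^{O(1)}$, and then into residue classes modulo the period of $\gamma\Gamma$. On each piece the summand is $\Phi(\varepsilon_0u(n)\gamma_0\Gamma)+O(1/M)$. This is a function of $u(n)$, with Lipschitz norm $M^{O(1)}$, on a nilmanifold of complexity $M^{O(1)}$ for the group $\exp\fh_1$. Since $d$ is coprime to the period, it suffices to show that $u$ equidistributes on each piece and on the multiples of $d$ in each piece.

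By \cite[Theorem 2.9]{GTnil}, a failure of $M^{-O(1)}$-equidistribution on such a progression yields a nontrivial horizontal character $\eta$ of height $M^{O(1)}$, such that $\eta\circ u$ has smoothness norm $M^{O(1)}$ along the progression. Let $i$ be maximal with $\eta|_{\fh_i}\ne0$. Then $\eta\circ u$ has degree at most $i$, and a multiple of $\eta|_{\fh_i}$ is an $i$-character of height $M^{O(1)}$. The bound on the coefficient of degree $i$ contradicts irrationality.

(3) Otherwise a single $i$-character $\xi$ satisfies $\|d^i\xi(u)\|_{\R/\Z}\le M^A(2P/|I|)^i$ for $PM^{-O(A)}$ values of $d$. Vinogradov's lemma \cite[Lemma 2.3]{MSTT} says that a polynomial which is within $\epsilon$ of an integer on a proportion $\delta$ of an interval, with $\delta/\epsilon$ large, has a multiple by some $1\le q\ll\delta^{-O(1)}$ of smoothness norm $\ll\delta^{-O(1)}\epsilon$. It gives $q\le M^{O(A)}$ with $\|q\xi(u)\|_{\R/\Z}\le M^{O(A)}|I|^{-i}$. This is impossible when $A'$ is large.
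\end{proof}

\subsection{Lifting from progressions}
Call a set of primes $\cP\subseteq[P,2P]$ {\em $Z$-admissible} if $P\ge Z$ and $|\cP|\ge P/(\log Z)^4$. The next result replaces nilsequences on the progressions $p\Z$ by a function on the whole interval. It is essential that the nilmanifold and the function $F$ do not change.

\begin{prop}\label{lift}
There are $c,C>0$ with the following property. Let $\cP\subseteq[P,2P]$ be $Z$-admissible, $|I|\ge PZ$, and $f_p\in\cK(I)$ for $p\in\cP$. Then there is $f\in\cK(I)$ such that
\begin{equation}\label{l1}
|\ip f\phi_{I,1}-\E_{p\in\cP}\ip{f_p}\phi_{I,p}|\le Z^{-c}\qquad\text{for all }\phi\in\cK(I).
\end{equation}
If $\cQ\subseteq[Q,2Q]$ is also $Z$-admissible and $|I|\ge(PQ)^C$, then $f$ can be chosen so that in addition
\begin{equation}\label{l2}
|\E_{q\in\cQ}\ip f{\phi_q}_{I,q}-\E_{p\in\cP,\,q\in\cQ}\ip{f_p}{\phi_q}_{I,pq}|\le Z^{-c}\qquad\text{for all }\phi_q\in\cK(I).
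\end{equation}
\end{prop}

\begin{proof}
Put $D=\sum_{i\ge1}\dim\fg_i$, $M_0=Z^{c_0}$ and $\eta=1/M_0$. We choose a large $A$, then $A'$ as in Lemma \ref{fact}(3), then a small $c_0$, and finally a large $C$.

\medskip
\noindent{\bf Step 1: Fix the tests.}
The set $\cK(I)$ is compact, convex, and invariant under unimodular scalars. By the minimax theorem we may therefore let $f$ depend on $\phi$ and $(\phi_q)$. Write these functions as convex combinations of elements of $\cN$. We obtain a finite probability space of {\em tests} $\omega$, each consisting of a modulus $q_\omega$ and a sequence $\phi_\omega=F(g_\omega\Gamma)$. If only \eqref{l1} is required, then $q_\omega=1$. Otherwise $q_\omega=1$ with probability $1/2$, and $q_\omega$ is uniform in $\cQ$ with probability $1/2$. Decomposing the $f_p$ in the same way gives a random pair $(p,g)$.

A {\em gauge} is a product of at most $D$ elements of $\Poly(\fg)$, each of which has denominator $p^s$ and is $\Gamma$-valued on $p\Z$. Multiplying $g$ on the right by a gauge does not change $F(g\Gamma)$ on $p\Z$. We claim that, outside a set of pairs $(p,g)$ of probability $O(\eta)$, there is a gauge $\beta$ such that
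\begin{equation}\label{claim}
\ip{F(g\beta\Gamma)}{\phi_\omega}_{I,q_\omega}=\ip{F(g\beta\Gamma)}{\phi_\omega}_{I,pq_\omega}+O(\eta)
\end{equation}
for all $\omega$ outside a set of probability $O(\eta)$. The mean of $F(g\beta\Gamma)$ over $(p,g)$ is then the required $f$.

\medskip
\noindent{\bf Step 2: Factorize the tests.}
Let $\bo=(\omega_1,\dots,\omega_r)$ with $r\le D+1$, and let $\bo'$ be $\bo$ without its last entry. Put $\bq=\prod_jq_{\omega_j}$, and work in the variable $m=n/\bq$ on $I/\bq$. Start with the trivial sequence and $M_\emptyset=M_0$. Recursively, Lemma \ref{fact}(1) gives a factorization
\begin{equation}\label{tests}
\big(t_{\bo'}(q_{\omega_r}m),\,g_{\omega_r}(\bq m)\big)=\varepsilon_\bo(m)\,t_\bo(m)\,\gamma_\bo(m)
\end{equation}
inside $\Poly(\ft_{\bo'}\oplus\fg)$. Its complexity $M_\bo$ satisfies $M_{\bo'}\le M_\bo\le M_0^{O_{A'}(1)}$, and $t_\bo\in\Poly(\ft_\bo)$ is $(M_\bo^{A'},1)$-irrational. None of this depends on $(p,g)$.

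When \eqref{l2} is required we need one more factorization. Apply Lemma \ref{fact}(1) to $(g,g_\omega)(q_\omega m)$ on $I/q_\omega$, starting from $(4PQ)^{D+1}$ and using a large fixed exponent. Let $b(g,\omega)\le(PQ)^{O(1)}$ be the resulting denominator. Any gauge can be absorbed into the rational factor. So Lemma \ref{fact}(2) gives, for all gauges $\beta$ at once,
\begin{equation}\label{aux}
\ip{F(g\beta\Gamma)}{\phi_\omega}_{I,eq_\omega}=\ip{F(g\beta\Gamma)}{\phi_\omega}_{I,edq_\omega}+O(\eta),\qquad e\in\{1,p\},
\end{equation}
whenever $d\le(2Q)^D$ is coprime to $C_0\,p\,b(g,\omega)$.

Call $\bo$ {\em bad} for $(p,g)$ in any of the following cases: $t_\bo$ is not $(M_\bo^A,p)$-irrational; $p\mid\bq$; or some prime $q_{\omega_j}$ with $j<r$ divides $b(g,\omega_r)$. By Lemma \ref{fact}(3) and admissibility, a random $\bo$ is bad for a random $(p,g)$ with probability at most $\eta^{D+4}$. After discarding $O(\eta)$ of the pairs, we may fix $(p,g)$ so that a random $(D+1)$-tuple has a bad initial segment with probability at most $\eta^{D+2}$.

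Call an $r$-tuple {\em regular} if, given it as an initial segment, this event has conditional probability at most $\eta^{D+2-r}$. The empty tuple is regular, and a regular tuple is not bad. By Markov's inequality, all but a proportion $\eta$ of the one-step extensions of a regular tuple are regular.

\medskip
\noindent{\bf Step 3: Construct the gauge.}
A {\em state} at $\bo$ consists of a gauge $\beta$ and an identity
$$(g\beta)(\bq m)=\varepsilon(m)u(m)\gamma(m),\qquad (u,t_\bo)\in\Poly(\fh).$$
Here $\varepsilon$ is smooth, $\gamma$ is rational, and $\fh\subseteq\fg\oplus\ft_\bo$ projects onto $\ft_\bo$ in every degree. Put $\fk_i=\fh_i\cap(\fg\oplus0)$, and call $\sum_{i\ge1}\dim\fk_i$ the {\em rank} of the state. We start at the empty tuple with $\beta=1$ and $u=g$, so that the rank is $D$.

Together with \eqref{tests}, a state gives a factorization of $(g\beta,g_{\omega_1},\dots,g_{\omega_r})(\bq m)$ with middle term $(u,t_\bo)$. We perform boundedly many of the two operations below. Thus its complexity $M$ always satisfies $M_\bo\le M\le M_\bo^{O(1)}$, with an exponent independent of $A$ and $A'$.

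{\em Extension.} A state at $\bo'$ gives a state at $\bo$ with the same gauge and rank. Indeed, the projection $\fh\oplus\fg\to\ft_{\bo'}\oplus\fg$ is onto in every degree. Lifting coefficients, we can lift $\varepsilon_\bo$ and $\gamma_\bo$ to a smooth $\hat\varepsilon$ and a rational $\hat\gamma$ in $\Poly(\fh\oplus\fg)$. The sequence $\hat\varepsilon^{-1}(u,t_{\bo'},g_{\omega_r})\hat\gamma^{-1}$ then has the form $(u',t_\bo)$. Take the inverse image of $\ft_\bo$ as the new $\fh$.

{\em Correction.} Call the state {\em settled} if $(u,t_\bo)$ is $(M^{A_0},p)$-irrational. Suppose that $\bo$ is not bad and that the state is not settled. Then some $i$-character $\xi$ of height $M^{A_0}$ satisfies
$$\xi(u,t_\bo)=\alpha+a/p^i,\qquad a\in\Z,\quad|\alpha|\le M^{A_0}|I/\bq|^{-i}.$$
If $\xi$ vanished on $\fk_i$, a multiple of it would descend to an $i$-character of $\ft_\bo$ of height $M^{O(1)}$. For large $A$ this contradicts the $(M_\bo^A,p)$-irrationality of $t_\bo$. So there is an integer vector $Y\in\fk_i$ of size $M^{O(1)}$ with $0<|\xi(Y)|\le M^{O(1)}<p$.

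The denominator $b$ of $\gamma$ is also less than $p$. We can therefore choose an integer $a'$, divisible by a sufficiently high power of $C_0b\bq$, with $a'\bq^i\xi(Y)\equiv a\pmod{p^i}$. Put $z=\exp(a'(n/p)^iY)$ and
$$\beta'(n)=\gamma^{-1}z^{-1}\gamma=\exp\big(-a'(n/p)^i\operatorname{Ad}_{\gamma(n/\bq)^{-1}}Y\big).$$
This sequence has denominator $p^s$ and is $\Gamma$-valued on $p\Z$. Moreover $g\beta\beta'=\varepsilon\,uz^{-1}\gamma$ and $\xi(uz^{-1},t_\bo)\in\alpha+\Z$. Apply the reduction \eqref{red} with the vector $Y/\xi(Y)$. It leaves $t_\bo$ unchanged. The new subfiltration still projects onto $\ft_\bo$, because $\xi|_{\fk_i}\ne0$. We obtain a state at $\bo$ whose rank is smaller by one.

Now proceed as follows. If the current state has an unsettled extension to some regular tuple, extend it and correct it. This can happen at most $D$ times. We therefore reach a state at a regular tuple $\bo'$, with gauge $\beta$, whose extension to $\bo=(\bo',\omega)$ is settled whenever $\bo$ is regular. This covers all $\omega$ outside a set of probability $\eta$.

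For such $\omega$, Lemma \ref{fact}(2) shows that the means of $F(g\beta\Gamma)\overline{\phi_\omega}$ over $I\cap\bq\Z$ and over $I\cap p\bq\Z$ differ by $O(\eta)$. If only \eqref{l1} is required, this is \eqref{claim}. Otherwise \eqref{claim} follows on applying \eqref{aux} with $d=\bq/q_\omega$.
\end{proof}

\section{Proof of Theorem \ref{local}}

Let $\Xi$ be large and put $I_h=(\Xi h,\Xi h+h]$, so that $dI_h=I_{dh}$. A {\em field} is a measurable function $f(h,n)$ of $h>0$ and $n\in I_h\cap\Z$. A sequence is regarded as a field that does not depend on $h$. We use the inner product
$$\ip f{f'}=\int_0^\infty\ip{f(h,\cdot)}{f'(h,\cdot)}_{I_h,1}\,\frac{dh}h,$$
its norm $\|\cdot\|$, and the corresponding $L^1$ norm $\|\cdot\|_1$. For sequences, this inner product is $\sum_nf(n)\overline{f'(n)}/n$. The dilations and their adjoints are
$$D_df(h,n)=f(dh,dn),\qquad D_d^*f(h,n)=d\,1_{d\mid n}\,f(h/d,n/d).$$
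For distinct primes $p$ and $q$ we have $D_pD_q^*=D_q^*D_p$.

Let $\cK$ be the set of fields with $f(h,\cdot)\in\cK(I_h)$ for all $h$. Then $D_d\cK\subseteq\cK$. Expanding $1_{d\mid n}$ in additive characters gives $D_d^*\cK\subseteq d\cK$. A field has {\em scale} $L$ if it is supported in $L/4\le h\le4L$. All choices below are made measurably in $h$. Define the energy
$$\cE(L)=\max\big\{2\operatorname{Re}\ip\vartheta g-\|g\|^2:\ g\in\cK\text{ is supported in }L\le h\le2L\big\}.$$
The maximum is taken separately for each $h$, and it is the integral against $dh/h$ of a function with values in $[0,2]$.

\begin{prop}\label{jump}
Put $t=\min(\log\log H,\ \log\log\Xi-\log\log H)$ and $K=e^{t/100}$. If $t$ is sufficiently large, there is $H'\in[H^K,H^{K+1}]$ such that
$$\cE(H')\ge\cE(H)-O(t^{-1/4}).$$
\end{prop}

We first show that this implies the theorem.

\begin{proof}[Proof of Theorem \ref{local}]
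Let $\sigma(x,L)$ be the supremum in the theorem for the interval $(x,x+L]$. Covering a long interval evenly by shorter ones gives
\begin{equation}\label{cover}
\sigma(x,L)\le\frac1L\int_x^{x+L}\sigma(y,y/\Xi)\,dy+O\Big(\frac{x+L}{\Xi L}+\frac1\Xi\Big).
\end{equation}
A similar inequality holds with shorter intervals of a fixed length. The function integrated in $\cE$ lies between $\sigma(\Xi h,h)^2/2$ and $2\sigma(\Xi h,h)$.

Fix a large $t_1$, take $H$ with $\log\log H\ge t_1$, and let $\Xi\to\infty$. Apply Proposition \ref{jump} repeatedly, until $\log\log\Xi-\log\log H'<t_1$. The successive values of $t$ first increase geometrically and then decrease geometrically. The total loss is therefore $O(t_1^{-1/4})$. The final $H'$ lies between $\Xi^{\exp(-t_1)}$ and $\Xi$, so Theorem A, after subdividing, gives $\cE(H')=o(1)$. Hence
$$\limsup_{\Xi\to\infty}\cE(H)\ll t_1^{-1/4}.$$
Now use \eqref{cover} with $\Xi=X/H$. Let $X$, then $L$, and then $t_1$ tend to infinity.
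\end{proof}

The rest of this section proves Proposition \ref{jump}. Put
$$\kappa=1/\log H,\qquad Z=\lfloor H^{1/K^2}\rfloor,\qquad R=H^K,\qquad k=\lceil K^6\rceil,\qquad\ell=100k.$$
The definition of $t$ gives
\begin{equation}\label{sizes}
\log Z\gg(\log H)^{0.98},\qquad\ell\ll(\log H)^{0.06},\qquad K^9\log H\le e^{-0.9t}\log\Xi.
\end{equation}
For $Z\le P\le H^{2K^3}$, let $\cP(P)$ be the set of primes in $(P,(1+\kappa)P]$, and put
$$A_P=\E_{p\in\cP(P)}D_p,\qquad\nu_P(n)=\E_{p\in\cP(P)}\,p\,1_{p\mid n}.$$
By the prime number theorem $|\cP(P)|\asymp\kappa P/\log P$, so $\cP(P)$ is $Z$-admissible. We call $P$ {\em small} if $P\le H^{1/K}$, and {\em large} if $P\ge H$. Since $\kappa\ell=o(1)$, every field constructed below has a scale, which is multiplied or divided by $P$ at each operation.

A quantity is {\em negligible} if it is at most $e^{O(\ell)}Z^{-c}$ for some constant $c>0$. We write $\approx$ for equality up to a negligible error, measured in $\|\cdot\|$ in the case of fields. By \eqref{sizes}, negligible quantities are less than $e^{-200k}$.

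\subsection{Sampling}
In the following lemma the modulus may be much larger than the intervals. The saving comes from averaging over their position.

\begin{lem}\label{sample}
Let $d$ be a product of at most $\ell+2$ independent random primes, each uniform in one of the sets $\cP(P)$. If $f,f'\in\cK$ have scale at least $H^{1/3}$, then
$$\E\ip{D_df}{D_df'}=\ip f{f'}+O(Z^{-1/3}).$$
\end{lem}

\begin{proof}
The left side is $\ip{\nu f}{f'}$, where $\nu(n)=\E\,d\,1_{d\mid n}$. Cover $I_h$ evenly by intervals of length $Z$. The endpoints contribute $O(ZH^{-1/3})$ after integration in $h$. By convexity it suffices to prove that
\begin{equation}\label{sup}
\E_x\sup_{\phi,\phi'\in\cN}\Big|\frac1Z\sum_{j\le Z}(\nu(x+j)-1)\phi(j)\overline{\phi'(j)}\Big|\ll Z^{-1/3},
\end{equation}
where $x$ ranges over any interval of length at least $\Xi$.

Fix $\phi$, $\phi'$ and a constant $r$, and expand the $2r$-th moment. We must estimate the means of
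$$\prod_{i\le2r}(d_i1_{d_i\mid x+j_i}-1),$$
where the $d_i$ are independent copies of $d$. By \eqref{sizes} we may take $x$ uniform modulo $\prod d_i$, with an error $O(\Xi^{-1/2})$. Call $i$ a singleton if the value $j_i$ occurs only once. The tuples $(j_i)$ with $v$ singletons form a proportion $O(Z^{-(2r-v)/2})$ of all tuples.

The mean over $x$ vanishes unless the $d_i$ of each singleton shares a prime with another $d_{i'}$. No prime in use divides two distinct numbers $x+j_i$. Hence the mean is at most $4^r\prod d_i/\operatorname{lcm}(d_i)$, where the product and the least common multiple are taken over the non-singletons. Exposing the primes one at a time shows that this bound has expectation at most
$$(O(\ell\log^4Z))^{O(\ell)}=Z^{o(1)}.$$
Now condition on the non-singletons. For a nonzero contribution, at least $v/2$ singletons must share a prime with an earlier index in some ordering that begins with the non-singletons. This has probability $O((\ell^2Z^{-1}\log^4Z)^{v/2})$.

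The moment is therefore at most $Z^{-r+o(1)}$. Sum over a $Z^{-1}$-net of size $Z^{O(1)}$ and take $r$ large. This proves \eqref{sup}.
\end{proof}

Let $B$ be a product of at most $\ell+2$ operators $A_P$. By Jensen's inequality and the lemma,
\begin{equation}\label{contr}
\|Bf\|^2\le\|f\|^2+O(M^2Z^{-1/3})\qquad\text{for }f\in M\cK\text{ of scale at least }H^{1/3}.
\end{equation}
No lower bound on the scale of $Bf$ is needed here.

\subsection{Approximate adjoints}

\begin{lem}\label{adj}
For each $f\in\cK$ of scale $L\ge H^{1/3}$ there is $U_Pf\in\cK$, with $h$-support contained in that of $f$ multiplied by $[P,(1+\kappa)P]$, such that
\begin{equation}\label{a1}
\ip{U_Pf}\phi=\ip f{A_P\phi}+O(Z^{-c})\qquad\text{for all }\phi\in\cK.
\end{equation}
Extend $U_P$ to $M\cK$ by scaling. Up to errors $O(MZ^{-c})$, it is linear and does not increase the norm. Moreover $U_PU_Qf\approx U_QU_Pf$. Finally, suppose that $L/Q\ge H^{1/3}$. Then
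\begin{equation}\label{a2}
A_QU_Pf\approx U_PA_Qf
\end{equation}
if $L\ge(PQ)^C$, and also if $P$ is large and $Q$ is small.
\end{lem}

\begin{proof}
For each $h$, the function $n\mapsto f(h/p,n/p)$ on $I_h\cap p\Z$ is the restriction of an element of $\cK(I_h)$. Apply Proposition \ref{lift} and integrate \eqref{l1} to obtain \eqref{a1}. If $P$ is large we use $H^{1/4}$ in place of $Z$, and the error is $O(H^{-c})$.

Two elements of $M\cK$ that have almost the same inner products with $\cK$ are close in norm, as one sees by testing against their difference. So \eqref{a1} determines $U_Pf$ up to a small error. It also gives approximate linearity, and it gives $U_PU_Qf\approx U_QU_Pf$ because $A_PA_Q=A_QA_P$. The norm bound follows from $\|U_Pf\|^2\approx\ip f{A_PU_Pf}$ and \eqref{contr}.

Suppose that $L\ge(PQ)^C$. Integrating \eqref{l2}, we find a field $f^+\in\cK$ that satisfies \eqref{a1} and also
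$$\ip{A_Qf^+}\phi\approx\ip{A_Qf}{A_P\phi}\approx\ip{U_PA_Qf}\phi\qquad(\phi\in\cK).$$
Since $f^+\approx U_Pf$, this proves \eqref{a2}.

Suppose instead that $P$ is large and $Q$ is small. Then $A_Q^*\phi\in2Q\cK$, and $QH^{-c}$ is negligible. Therefore
$$\ip{A_QU_Pf}\phi\approx\ip f{A_PA_Q^*\phi}=\ip{A_Qf}{A_P\phi}\approx\ip{U_PA_Qf}\phi.\qedhere$$
\end{proof}

By this lemma and \eqref{contr}, each application of one of these operators adds only $O(MZ^{-c})$ to the distance between two elements of $M\cK$. We may thus use the relations $\ell^{O(1)}$ times, with $M=e^{O(\ell)}$, and the total error is negligible.

Now fix a small $P$, and write $A=A_P$, $U=U_P$ and $S=AU$. At scales at least $H^{1/2}$ the operators $A$ and $U$ commute approximately. For $f\in\cK$ of such a scale, define a linear functional on real polynomials of degree at most $4\ell$ by
$$\Lambda_f(x^j)=\|U^jf\|^2.$$
The relations give $S^jf\approx A^jU^jf$ and, whenever $i+j\le4\ell$,
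\begin{equation}\label{mom}
\ip{S^if}{S^jf}\approx\Lambda_f(x^{i+j}),\qquad\|A^iU^jf\|^2\approx\Lambda_f(x^{i+j})\quad(i\le j+1).
\end{equation}

\begin{lem}\label{pos}
If $\pi$ has degree at most $4\ell$ and $0\le\pi\ll1$ on $[0,1]$, then $\Lambda_f(\pi)$ is nonnegative up to a negligible error.
\end{lem}

\begin{proof}
By the Markov--Luk\'acs theorem, $\pi=a^2+x(1-x)b^2$ with $\deg a\le2\ell$ and $\deg b<2\ell$. Both $a$ and $b$ are bounded on $[1/4,3/4]$, so their coefficients are $e^{O(\ell)}$. Put $f'=b(S)f$. Then
$$\Lambda_f(\pi)\approx\|a(S)f\|^2+\|Uf'\|^2-\|U^2f'\|^2,$$
and $U$ does not increase the norm.
\end{proof}

\subsection{Extrapolation}
The left side in the next lemma involves fields whose scale may be far below $1$. On the right side all scales are at least $H^{K^4/2}$, so Lemma \ref{adj} applies there even to large primes.

\begin{lem}\label{extra}
There are real numbers $c_j$, depending only on $k$ and with $\sum|c_j|\le3^\ell$, that have the following property. Let $f,f'\in\cK$ have scale at least $H^{1/2}$. Let each of $B,B'$ be a product of at most two operators $A_Q$ with $Q$ large. Then
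$$\ip{BS^\ell f}{B'S^\ell f'}=\sum_{j\le\ell-k}c_j\ip{BA^jU^\ell f}{B'A^jU^\ell f'}+O(e^{-100k}).$$
\end{lem}

\begin{proof}
Put $y=BU^\ell f$ and $y'=B'U^\ell f'$. For $0\le j\le\ell$, let $e_j$ be a product of $\ell-j$ independent random primes from $\cP(P)$. Define a linear functional by
$$\Theta(x^j)=\E\ip{D_{e_j}A^jy}{D_{e_j}A^jy'}.$$
The left side of the lemma is $\approx\Theta(x^\ell)$. If $j\le\ell-k$, then $A^jy$ and $A^jy'$ have scale at least $P^kH^{-4K^3}\ge H^{K^4/2}$. Lemma \ref{sample} therefore gives
\begin{equation}\label{known}
\Theta(x^j)\approx\ip{A^jy}{A^jy'}\qquad(j\le\ell-k).
\end{equation}

Next we bound $\Theta((1-x)^j)$ for $j\le\ell$. For any fields $a,a'$,
$$\tfrac12\E_{p,p'}\ip{(D_p-D_{p'})a}{(D_p-D_{p'})a'}=\E_p\ip{D_pa}{D_pa'}-\ip{Aa}{Aa'}.$$
Applying this $j$ times gives the exact formula
$$\Theta((1-x)^j)=2^{-j}\,\E\ip{\nabla y}{\nabla y'},\qquad\nabla=D_{e_j}\prod_{i\le j}(D_{p_i}-D_{p_i'}).$$
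Each field $\nabla U^\ell f$ lies in $2^j\cK$ and has the same scale as $f$. Since $B$ commutes with $\nabla$, we may remove $B$ by \eqref{contr}. The same identity, Lemma \ref{sample} and \eqref{mom} then show that, up to negligible errors,
$$2^{-j}\E\|\nabla y\|^2\le2^{-j}\E\|\nabla U^\ell f\|^2\approx\sum_{i\le j}(-1)^i\binom ji\|A^iU^\ell f\|^2\approx\Lambda_f\big(x^\ell(1-x)^j\big).$$
On $[0,1]$ we have $x^\ell(1-x)^j\le4^{-j}$, so Lemma \ref{pos} bounds the last expression by $O(4^{-j})$. The same holds for $y'$. By Cauchy--Schwarz, $\Theta((1-x)^j)\ll4^{-j}$.

Finally write $x^\ell=\sum_{j\le\ell}\binom\ell j(x-1)^j$. Define the $c_j$ as the coefficients of the polynomial formed by the terms with $j\le\ell-k$, and evaluate that polynomial by \eqref{known}. The other terms contribute
$$\ll4^{-99k}\sum_{i<k}\binom{100k}i\le4^{-99k}(100e)^k\le e^{-100k}.\qedhere$$
\end{proof}

\subsection{Passing to longer intervals}
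Let $\E_P$ be the average over the powers of $1+\kappa$ in $[H^{1/K^2},H^{1/K}]$, with weights proportional to $1/\log P$. Define $\E_Q$ in the same way on $[H^{K^2},H^{K^3}]$. The weight of $Q$ is $\asymp\kappa/(t\log Q)$, and similarly for $P$. A direct second moment computation shows that $\E_P\nu_P$ and $\E_Q\nu_Q$ differ from $1$ by $O(1/t)$ in mean square on every dyadic interval beyond $\Xi$. This is the Tur\'an--Kubilius inequality. Put
$$\mathbf A=\E_Q\,A_{QR}^*A_Q,\qquad\mathbf U=\E_Q\,A_QU_{QR}.$$
Since $\vartheta(pn)=-\vartheta(n)$ for $p\nmid n$, every $g\in\cK$ of scale at least $H^{1/2}$ satisfies
\begin{equation}\label{tk}
\E_P\ip\vartheta{-A_Pg}=\ip\vartheta g+O(t^{-1/2}),\qquad\ip\vartheta{\mathbf Ag}=\ip\vartheta g+O(t^{-1/2}).
\end{equation}
Thus $\mathbf A$ preserves the correlation with $\vartheta$, whereas $\mathbf U$ preserves $\cK$. We show that they almost agree on the range of $S^\ell$.

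\begin{lem}\label{agree}
Let $f\in e^{7k}\cK$ have scale at least $H^{1/2}$, and put $v=S^\ell f$. Then
$$\|\mathbf Av-\mathbf Uv\|^2\ll(1+\|v\|^2)/t.$$
\end{lem}

\begin{proof}
For two values $Q,Q'$, consider
\begin{align*}
J_1(v)&=\ip{A_{Q'R}A_Qv}{A_{QR}A_{Q'}v},\\
J_2(v)&=\ip{A_Qv}{A_{QR}A_{Q'}U_{Q'R}v},\\
J_3(v)&=\ip{A_QU_{QR}v}{A_{Q'}U_{Q'R}v}.
\end{align*}
The averages of $J_2$ and $J_3$ are $\ip{\mathbf Av}{\mathbf Uv}$ and $\|\mathbf Uv\|^2$. For distinct primes we have $\ip{D_q^*a}{D_{q'}^*a'}=\ip{D_{q'}a}{D_qa'}$. So $\|\mathbf Av\|^2$ is the average of $J_1$, apart from the terms with $q=q'$. Those terms have $Q=Q'$, and they contribute
$$\ll\E_Q\,\frac\kappa{t\log Q}\cdot\frac{\log(QR)}\kappa\,\|A_Qv\|^2\ll\frac{1+\|v\|^2}t$$
by \eqref{contr}. It remains to show that $J_1(v),J_2(v),J_3(v)$ differ by $O(e^{-k})$.

The operators $U_{QR}$ and $U_{Q'R}$ commute approximately with $A$ and $U$. Hence Lemma \ref{extra} applies to each $J_i$, with $f$, $U_{QR}f$ or $U_{Q'R}f$ as inputs. It gives
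$$J_i(v)=\sum_{j\le\ell-k}c_jJ_i(A^jU^\ell f)+O(e^{14k-100k}),\qquad i=1,2,3.$$
The fields $v'=A^jU^\ell f$ in this sum have scale at least $H^{K^4}$. This exceeds any fixed power of $QQ'R$. So \eqref{a1} and \eqref{a2} may be used for all the operators in the $J_i$, and they give $J_3(v')\approx J_2(v')\approx J_1(v')$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{jump}]
{\bf Step 1: Find an almost invariant maximizer.}
The suprema of $\cE$ over the intervals $[H^{1-i/K},H]$, $0\le i\le\sqrt t$, are increasing in $i$ and bounded. Two consecutive ones differ by $O(t^{-1/2})$. We can therefore choose $H_1\in[H^{1/2},H]$ such that
$$\cE(H_1)\ge\cE(H),\qquad\cE(H_1/P)\le\cE(H_1)+O(t^{-1/2})\quad\text{for all small }P.$$
Let $g$ attain $\cE(H_1)$. Up to a set of measure $O(\kappa)$, the field $-A_Pg\in\cK$ is supported in $H_1/P\le h\le2H_1/P$. Hence
$$2\operatorname{Re}\ip\vartheta{-A_Pg}-\|A_Pg\|^2\le2\operatorname{Re}\ip\vartheta g-\|g\|^2+O(t^{-1/2}).$$
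Average over $P$ and use \eqref{tk}. We find a small $P$ with $\|A_Pg\|^2\ge\|g\|^2-O(t^{-1/2})$. Use this $P$ to define $A$, $U$ and $S$. By \eqref{mom},
\begin{equation}\label{defect}
\Lambda_g(1-x)\le O(t^{-1/2}).
\end{equation}

\medskip
\noindent{\bf Step 2: Approximate $g$ from the range of $S^\ell$.}
Put
$$\chi(x)=\sum_{j=0}^k\binom{\ell+j-1}j(1-x)^j,\qquad\psi(x)=x^\ell\chi(x).$$
For $x\in[0,1]$, $\psi(x)$ is the probability of at most $k$ failures in $\ell+k$ independent trials with success probability $x$. So $0\le\psi\le1$, and Markov's inequality gives $(1-\psi)^2\le101(1-x)$. The absolute values of the coefficients of $\chi$ have sum at most $2^k\binom{101k}k\le e^{7k}$.

Thus $f=\chi(S)g$ belongs to $e^{7k}\cK$. Put $v=S^\ell f$. By \eqref{mom}, Lemma \ref{pos} and \eqref{defect},
$$\|g-v\|^2\approx\Lambda_g((1-\psi)^2)\le O(t^{-1/2}).$$

\medskip
\noindent{\bf Step 3: Compare the energies.}
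Put $g'=\mathbf Ug\in\cK$ and $H'=H_1R$. Up to negligible errors, \eqref{contr} and Lemma \ref{adj} give $\|g'\|\le\|g\|$ and $\|g'-\mathbf Uv\|\le\|g-v\|$. Each $D_q^*$ preserves $\|\cdot\|_1$, so
$$\|\mathbf A(g-v)\|_1\le\E_Q\|A_Q(g-v)\|_1\ll t^{-1/4}.$$
With Lemma \ref{agree} this gives $\|g'-\mathbf Ag\|_1\ll t^{-1/4}$. By \eqref{tk},
$$\ip\vartheta{g'}=\ip\vartheta g+O(t^{-1/4}).$$
Up to a set of measure $O(\kappa)$, the field $g'$ is supported in $H'\le h\le2H'$. Therefore $\cE(H')\ge\cE(H_1)-O(t^{-1/4})$.
\end{proof}

\section{Proof of Theorem \ref{main}}

If \eqref{sarnak} fails, we can choose $N_i$ along which its averages have a nonzero limit and the empirical measures converge. So it suffices to prove Theorem 1.1$'$.

In this section $\epsilon>0$ is small and fixed. We write $\cP(Q)$ for the set of primes in $(Q,(1+\epsilon)Q]$, and $\nu_Q=\E_{p\in\cP(Q)}\,p\,1_{p\mid n}$. Averages over $Q$ run over powers of $1+\epsilon$, with weights proportional to $1/\log Q$. We need two lemmas. The first will let us pass from the residue class $0$ to all residue classes.

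\begin{lem}\label{sub}
Let $\cP$ and $\cQ$ be disjoint sets with at least $N$ elements each. Let $r_v$, $v\in\cP\cup\cQ$, be independent random variables. Let $k_{p,q}(r,r';\psi,\phi)\in[-2,2]$ be defined for $\psi\in\mathcal A$ and $\phi\in\mathcal B$. Suppose that $\cP$, $\cQ$, $\mathcal A$, $\mathcal B$ and the ranges of the $r_v$ all have at most $e^h$ elements, where $h\ge1$. Then
\begin{multline*}
\E\max_{(\psi_p),(\phi_q)}\E_{p,q}\,k_{p,q}(r_p,r_q;\psi_p,\phi_q)\\
\le\max_{\psi(\cdot,\cdot),\,\phi(\cdot,\cdot)}\E\,\E_{p,q}\,k_{p,q}\big(r_p,r_q;\psi(p,r_p),\phi(q,r_q)\big)+O(h^{1/2}N^{-1/4}).
\end{multline*}
\end{lem}

\begin{proof}
Put $m=\lceil\sqrt N\rceil$. Fix the values of the $r_v$ and an optimal family $(\psi_p)$. Sample $p_1,\dots,p_m$ independently from $\cP$. By Hoeffding's inequality and a union bound over $\mathcal B$, the sample mean approximates $\E_p$ for each $q$, uniformly in $\phi$, with expected error $O(\sqrt{h/m})$. So for some sample we lose only this amount by taking each $\phi_q$ to be optimal against the sample.

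This choice has the form $\phi(q,r_q)$, where the function $\phi(\cdot,\cdot)$ is determined by $(p_i,r_{p_i},\psi_{p_i})_{i\le m}$. It therefore belongs to a fixed family of at most $e^{3mh}$ functions.

Apply Hoeffding's inequality to the variables $r_q$, with a union bound over this family and over $(p,r_p,\psi)$. It allows us to replace $\E_qk_{p,q}$ by its expectation in the $r_q$, with expected error $O(\sqrt{mh/N})$. The optimal $\psi_p$ then depends only on $p$, $r_p$ and the function $\phi(\cdot,\cdot)$. A last application of Hoeffding's inequality, to the variables $r_p$ and with a union bound over the family, finishes the proof.
\end{proof}

\begin{lem}\label{vn}
Let $\cC_0\subseteq[-1,1]^{H_0}$ satisfy $1+\log|\cC_0|\le\epsilon^2H_0$. There are $s$ and $\sigma>0$ such that, for every large $R_1$, there is $R\ge2$ with the following property. Let $Q$ and $L/Q$ be sufficiently large, let $p\in\cP(Q)$, and let $\Psi:\Z\to[-1,1]$ satisfy
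$$\E_{n\le L}\|j\mapsto\Psi(n+pj)\|_{U^s[R_1]}\le\sigma.$$
Then
$$\E_{q\in\cP(QR)}\E_{n\le L}\max_{\phi\in\cC_0}\big|\E_{j\le H_0}\Psi(n+qj)\phi(j)\big|\ll\epsilon,$$
with an absolute implied constant.
\end{lem}

\begin{proof}
Take $r=\lceil\epsilon^2H_0\rceil$ and $s=H_0$. Bound the maximum by the $\ell^{2r}$ norm over $\cC_0$, noting that $|\cC_0|^{1/2r}\le2$, and expand. The tuples $(j_1,\dots,j_{2r})$ in which no value occurs exactly once form a proportion $O(r/H_0)^r$. They contribute $O(\epsilon)$. It remains to make
$$\E_{q\in\cP(QR)}\E_{n\le L}\Psi(n+qj_0)\prod_{j\ne j_0}f_j(n+qj)$$
smaller than $\epsilon^{2r}$, for any $j_0\le H_0$ and any functions $|f_j|\le1$.

Let $W$ be the product of the primes up to a large constant. For $(b,W)=1$, the function $\frac{\varphi(W)}W\Lambda(W\cdot+b)-1$, where $\Lambda$ is the von Mangoldt function, has arbitrarily small Gowers norm of any fixed order on long intervals \cite{GTlin,GTmob,GTZ}. By the Cauchy--Schwarz argument of \cite{FHK} (see also \cite[Section 3]{Tao}), we may thus replace $\cP(QR)$ by the integers of $(QR,(1+\epsilon)QR]$ that are coprime to $W$. The error is as small as we wish, and $W$ depends only on $\epsilon$ and $H_0$.

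Split these integers into progressions $q=q_0+Wpu$, $1\le u\le R_1$. This omits a proportion $O(WR_1/(\epsilon R))$. Replace $n$ by $n-qj_0$, and split the range of $n$ into progressions $n_0+pn'$, $1\le n'\le R_1$. In the variables $n'$ and $u$, the forms that occur are $n'+W(j-j_0)u$. By the generalized von Neumann inequality, the average tends to $0$ with $\|\Psi(n_0+p\,\cdot)\|_{U^s[R_1]}$, at a rate depending only on $W$ and $H_0$. Choose $\sigma$ accordingly, and then take $R$ large in terms of $R_1$.
\end{proof}

\begin{proof}[Proof of Theorem 1.1$'$]
We may assume that $a(n)=f(T^nx)$ takes values in $[-1,1]$. Suppose for a contradiction that $\E_{n\le N_i}\mu(n)a(n)\to c>0$. Fix $2\tau<\theta<\theta'<1$. Implied constants without subscripts depend only on $\tau$, $\theta$ and $\theta'$.

The function $f$ is uniformly continuous and the $\overline d_H$-balls are open. The complexity hypothesis therefore gives the following. For every $\delta>0$ there are arbitrarily large $H$, and sets $\cC\subseteq[-1,1]^H$ with $|\cC|\le\exp(H^\tau)$, such that
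\begin{equation}\label{code}
\limsup_{i\to\infty}\E_{n\le N_i}\min_{\phi\in\cC}\E_{j\le H}|a(n+j)-\phi(j)|\le\delta.
\end{equation}
We call the elements of $\cC$ codewords.

Apply this with $\delta=\epsilon^2$ and a large length $H_0$. Let $\cC_0$ consist of the subwords of length $H_0$ of concatenations of two codewords. Then $1+\log|\cC_0|\le\epsilon^2H_0$. Take $s$ and $\sigma$ from Lemma \ref{vn}. By \eqref{gowers}, choose $R_1$ so that the upper mean of $\|\mu(n+\cdot)\|_{U^s[R_1]}$ is at most $\epsilon^2\sigma$. Take the corresponding $R$, and put $Y_i=RN_i/(1+\epsilon)$.

\medskip
\noindent{\bf Step 1: Replace $\mu$ by a sequence of low complexity.}
For $p\in\cP(Q)$ and $q\in\cP(QR)$, put $b_{p,q}(n)=1_{q\mid n}\,a(pn/q)$, and put $u_Q=\E_{p,q}\,q\,b_{p,q}$. For $n\le Y_i$ these involve only values of $a$ up to $N_i$. For large $Q$, multiplicativity gives
\begin{equation}\label{uq}
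\E_{n\le Y_i}\mu(n)u_Q(n)=\E_{n\le N_i}\nu_Q(n)\mu(n)a(n)+O(\epsilon).
\end{equation}

Pass to a subsequence along which the joint statistics on $[1,Y_i]$ of $\mu$ and of the countably many $b_{p,q}$ converge to a stationary process. In that process, let $w_0$ be the conditional expectation of $\mu(0)$ given all the $b_{p,q}(j)$, $j\in\Z$. It has the same correlation with every $u_Q$ as $\mu$ has. The conditioning $\sigma$-algebra is shift invariant. By Jensen's inequality, the expected $U^s[R_1]$ norm of the process of shifts of $w_0$ is therefore at most $\epsilon^2\sigma$.

Approximate $w_0$ in $L^2$ by a continuous $[-1,1]$-valued function of finitely many of the $b_{p,q}(j)$. Make the error at most $\epsilon$, and so small that the expected $U^s[R_1]$ norm is at most $2\epsilon^2\sigma$. Evaluating this function along the integers gives a sequence $w(n)$.

For large $H$, a window of $b_{p,q}$ of length $H$ is determined by a residue modulo $q$ and a window of $a$ of length $H$. Hence, for any $\delta>0$, there are arbitrarily large $H$ at which \eqref{code} holds both for $a$ on $[1,N_i]$ and for $w$ on $[1,Y_i]$, with $\exp(O_w(H^\tau))$ codewords. We fix $\delta$ very small in terms of $\epsilon$, $\sigma$ and $s$.

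\medskip
\noindent{\bf Step 2: Choose the scales.}
For such an $H$, let $\E_Q$ denote the average over $H^\theta\le Q\le H^{\theta'}$. The functions $\E_Q\nu_Q$ and $\E_Q\nu_{QR}$ have mean square $O(1)$, and $|u_Q|\le\nu_{QR}$. If we average also over $J$ widely separated values of $H$, then the average of the $\nu_Q$ has variance $O(1/J)$. By \eqref{uq}, there are therefore arbitrarily large $H$ of this kind for which $\mu$ has limiting correlation at least $c-O(\epsilon)$ with $\E_Qu_Q$. By Step 1 the same is true of $w$. Fix such an $H$, and let $i$ be large.

Cut $w$ into consecutive blocks of length $H$, with the best offset, and replace each block by its nearest codeword. Then replace by zero each block in which the windows of length $R_1$ have mean $U^s[R_1]$ norm greater than $\sigma/10$. Call the result $\tilde w$. Similarly replace the blocks of $a$ of length $H$ by codewords, and then replace the blocks of length $H_0$ of the new sequence by their nearest codewords. Call the result $\tilde a$. We continue $\tilde w$ by zero blocks, and $\tilde a$ by codewords, beyond their ranges.

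By Markov's inequality, $\tilde w$ and $\tilde a$ differ from $w$ and $a$ by $O(\epsilon^2)$ in mean square. Let $\mathcal A$ and $\mathcal B$ be the sets of windows of length $H$ of $\tilde w$ and of $\tilde a$. Both have $\exp(O_w(H^\tau))$ elements, and every subword of $\tilde a$ of length $H_0$ lies in $\cC_0$. The mean square bounds for $\E_Q\nu_Q$ and $\E_Q\nu_{QR}$ show that the two replacements change the correlation by $O(\epsilon)$. So for some $Q\in[H^\theta,H^{\theta'}]$, with $V=QY_i$,
\begin{equation}\label{corr}
\E_{p\in\cP(Q),\,q\in\cP(QR)}\frac{pq}V\sum_{m\le V/pq}\tilde w(qm)\tilde a(pm)\ge c-O(\epsilon).
\end{equation}

\medskip
\noindent{\bf Step 3: Pass to all residue classes.}
Put $L=\lfloor QH\rfloor$, so that $pq\le L$. For $\psi\in\mathcal A$ and $\phi\in\mathcal B$ define
$$k_{p,q}(r,r';\psi,\phi)=\frac{pq}L\sum_{\substack{n\le L\\ n\equiv r\,(p),\ n\equiv r'\,(q)}}\psi(\lceil n/p\rceil)\,\phi(\lceil n/q\rceil).$$
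Let $z$ be uniform in $[1,V]$, and put $r_v=-z\bmod v$. Take $\psi_p(j)=\tilde w(\lfloor z/p\rfloor+j)$ and $\phi_q(j)=\tilde a(\lfloor z/q\rfloor+j)$. The mean of $k_{p,q}(r_p,r_q;\psi_p,\phi_q)$ over $z$, $p$ and $q$ is the left side of \eqref{corr}, up to $o(1)$ as $i\to\infty$.

As $i\to\infty$, the residues $r_v$ become independent and uniform. Apply Lemma \ref{sub} with $h=O_w(H^\tau)$ and $N\gg\epsilon H^\theta/\log H$. Its error tends to $0$ as $H\to\infty$, because $2\tau<\theta$. We obtain functions $\Psi_p$ and $\Phi_q$ on $[1,L]$ such that
$$\E_{p,q}\E_{n\le L}\Psi_p(n)\Phi_q(n)\ge c-O(\epsilon).$$
Here $\Psi_p$ is an initial part of a word of $\mathcal A$ on {\em every} residue class modulo $p$. Likewise $\Phi_q$ is an initial part of a word of $\mathcal B$ on every residue class modulo $q$.

Extend $\Psi_p$ by zero. By the construction of $\tilde w$, it satisfies the hypothesis of Lemma \ref{vn}. Replace $n$ by $n+qj$ and average over $j\le H_0$, at a cost of $O(RH_0/H)$. Away from the ends, the word $(\Phi_q(n+qj))_{j\le H_0}$ belongs to $\cC_0$. Lemma \ref{vn} therefore bounds the last display by $O(\epsilon)$. Thus $c\ll\epsilon$, which is false when $\epsilon$ is small.
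\end{proof}

\begin{rem}\label{limit}
The restriction $\tau<1/2$ is used only in applying Lemma \ref{sub}, where the number of primes must exceed the square of the logarithm of the number of codewords. Zero entropy bounds that logarithm only by $o(H)$. The argument therefore does not give the full conjecture with ordinary averages.
\end{rem}

\begin{ques}
Does Theorem \ref{main} hold for every $\tau<1$?
\end{ques}

\section{Proof of Corollaries \ref{log} and \ref{apps}}

\begin{proof}[Proof of Corollary \ref{log}]
Tao \cite[Theorem 1.8]{Tao} proved that the logarithmic Chowla and Sarnak conjectures for $\lambda$ are equivalent to the following statement, for every $s$:
$$\sum_{X/\omega\le n\le X}\frac{\|\lambda\|_{U^s([n,n+H]\cap\Z)}}n=o_{H\to\infty}(\log\omega)\qquad(2\le H\le\omega\le X).$$
He also showed that it suffices to prove this with the Gowers norm replaced by the maximal correlation with $F(g^hx_0)$, $g\in G$, for each fixed $G/\Gamma$, $F$ and $x_0$. That statement follows from Theorem \ref{local} by subdividing into intervals of a fixed large length and summing over dyadic ranges.

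It remains to pass from $\lambda$ to $\mu=\lambda\mu^2$. The function $\mu^2$ is a limit in mean of periodic functions, and the product of $(X,T)$ with a finite cycle has zero entropy. The assertion for $\mu$ follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{apps}]
In case (1), points with the same first $n$ symbols are within $O(1/n)$ of each other in $\overline d_n$, for the standard metric. In case (2), if $h$ has H\"older exponent $\beta$, then $\overline d_n\ll n\,d^\beta$. So $S_n$ grows at most polynomially. In case (3) we have $\overline d_n\ll\exp(n^\tau)\,d$, and so $S_n\ll_\epsilon\exp(n^\tau\dim X)$. In each case Theorem \ref{main} applies with any exponent in $(\max(\tau,0),1/2)$.
\end{proof}

\end{document}
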